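\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{context}[thm]{Context}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\TF}{TF}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
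\title[Exotic compactifications]{Exotic compactifications of the universal moduli of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the open substacks of the stack of rank $r$ torsion-free sheaves on stable curves that admit a proper moduli space. For $r=1$, the fine ones are known to be projective and to be cut out by numerical inequalities. We show that both statements fail in every rank $r\geq 2$ once the genus is large. In particular, we construct a fine proper moduli space containing two non-isomorphic sheaves with a nonzero map between them, so that it is not the stable locus of any stability condition.

We also construct proper good moduli spaces, in every rank, for a class of nonlinear stability conditions on nodal curves. The main step is a version of Langton's theorem that uses no slope function.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
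\tableofcontents

\section{Introduction}

A moduli space of sheaves is traditionally built by choosing a stability condition and then proving that the semistable objects have a proper moduli space. The theory of good moduli spaces \cite{Alp13,AHH23} allows one to reverse the order, and to ask for \emph{all} open conditions that lead to a proper moduli space.

For sheaves on curves, the known answers are very rigid. On a smooth curve, Fernandez Herrero, Wei{\ss}mann and Zhang \cite{FHWZ25} proved that slope semistability is the only such condition, in every rank. In rank one, Pagani and Tommasi \cite{PT24} proved that every fine compactified universal Jacobian over $\Mbar_g$ is isomorphic to the projective one of Caporaso \cite{Cap94}. On a single nodal curve there are more possibilities, but each compactified Jacobian that is a limit of Jacobians is cut out by inequalities on the Euler characteristics of subsheaves \cite{PT24,Viv23,FPV24}.

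This paper concerns the remaining case, of higher rank on nodal curves. Pandharipande \cite{Pan96} constructed a projective compactification of the universal moduli of vector bundles, and the results above suggest two questions. Is every such compactification projective? Is every one of them defined by a stability condition? We show that the answer to both is no.

Let $\TF_g(r,\chi)\to\Mbar_g$ be the stack of pairs $(C,F)$, where $C$ is a stable curve and $F$ is a torsion-free sheaf of Euler characteristic $\chi$ that has rank $r$ on every component.

\begin{defn}[Modular compactifications]
A \emph{modular compactification} is a nonempty open substack $\cU\subset\TF_g(r,\chi)$ that admits a proper good moduli space $U$ relative to $\Mbar_g$. It is \emph{fine} if all of its sheaves are simple, and \emph{projective} if $U$ carries a line bundle that is ample relative to $\Mbar_g$.
\end{defn}

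Pandharipande's compactification is fine when $\chi$ is coprime to $r(2g-2)$. Our main result holds for all such $\chi$.

\begin{introthm}\label{T:main}
Let $r\geq 2$, $g\geq 2r+60$ and $\gcd(\chi,r(2g-2))=1$.
\begin{enumerate}
\item There is a fine modular compactification $\cU^{\mathrm{ex}}\subset\TF_g(r,\chi)$ that contains two non-isomorphic sheaves $F_1,F_2$ on the same curve with $\operatorname{Hom}(F_1,F_2)\neq 0$. It is not projective.
\item There is a fine modular compactification that is the semistable locus of a stability rule, as defined below, but is not projective.
\end{enumerate}
Both agree with the locus of stable sheaves over all irreducible curves.
\end{introthm}

Stable objects of the same class satisfy Schur's lemma, whether stability is defined by a polarization, by a Bridgeland stability condition, or by an abstract slope in the sense of Rudakov \cite{Rud97}. Hence $\cU^{\mathrm{ex}}$ does not arise from any of these, even after restriction to a single curve. We have not tried to optimize the bound on $g$, and we do not give a list of all modular compactifications. The theorem shows that such a list cannot take the form that it has in rank one.

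\subsection*{Nonlinear stability conditions}
The \emph{class} of a sheaf on a nodal curve consists of its ranks on the components and its Euler characteristic. A \emph{stability rule} $\sigma$ assigns a sign in $\{-1,0,1\}$ to every class whose ranks lie between $0$ and $r$. The main axiom concerns three classes that add up to the class of the sheaves being parameterized: either all three signs vanish, or both $1$ and $-1$ occur (Definition \ref{D:rule}). A sheaf is $\sigma$-semistable if it has no subsheaf of positive sign.

\begin{introthm}[= Theorem \ref{T:moduli}]\label{T:rules}
For every stability rule on a family of nodal curves, the semistable sheaves form an open substack that admits a proper good moduli space relative to the base.
\end{introthm}

A stability rule does not measure \emph{how} unstable a sheaf is, so there is no Harder--Narasimhan slope to decrease in the course of semistable reduction. We replace it by a torsion class on the thickenings of the special fiber. We also show that Schur's lemma is the only obstruction to a numerical description: a fine modular compactification that satisfies it is cut out by a condition on the classes of subsheaves (Proposition \ref{P:schur}).

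\subsection*{Informal description of the example}
When a polarization crosses a wall, the nonsplit extensions of a sheaf $I$ by a sheaf $K$ are exchanged for extensions in the opposite order. If the space of pairs $(K,I)$ of given classes is disconnected, one may perform the exchange over some of its components and not over the others. The result contains an extension $F_1$ with quotient $I$ and an extension $F_2$ with subsheaf $I$.

On a reducible curve, $K$ may have different ranks on different components. Such a sheaf does not deform to a smooth curve, and nothing forces its moduli space to be connected. Our sheaves $K$ live on a curve with the dual graph in Figure \ref{F:graph}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[every node/.style={circle,draw,inner sep=1pt,minimum size=17pt,font=\small}]
\node[fill=red!15] (v1) at (2,1.6) {$v_1$};
\node[fill=red!15] (v2) at (5.6,1.6) {$v_2$};
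\node[fill=gray!20] (y1) at (0,0) {$y_1$};
\node[fill=gray!20] (y3) at (2.4,0) {$y_3$};
\node[fill=gray!20] (y4) at (4.8,0) {$y_4$};
\node[fill=gray!20] (y2) at (8.4,0) {$y_2$};
\node[fill=gray!50] (a) at (6.3,0) {$a$};
\node (w) at (3.6,-1.8) {$w$};
\node (c1) at (-1.2,0) {$c_1$};
\node (c3) at (1.3,0) {$c_3$};
\node (c4) at (3.7,0) {$c_4$};
\node (c2) at (9.6,0) {$c_2$};
\draw[very thick] (v1)--(y3)--(v2)--(y4)--(v1);
\draw (v1)--(y1) (v2)--(y2) (y1)--(c1) (y2)--(c2) (y3)--(c3) (y4)--(c4);
\draw (w)--(y1) (w)--(y2) (w)--(y3) (w)--(y4);
\draw[double] (y4)--(a);
\end{tikzpicture}
\caption{The sheaf $K$ has rank $2$ on the rational components $v_i$, rank $1$ on the $y_i$, rank $r$ on $a$, and rank $0$ elsewhere.}\label{F:graph}
\end{figure}

One can think of the moduli of $K$ as lying over a circle of parabolic weights, which flow around the cycle $v_1y_3v_2y_4$. A rank two bundle on $\bP^1$ with only two parabolic points decomposes, so each $v_i$ forbids an arc of this circle. If the two forbidden arcs are disjoint, then what remains is disconnected. The other components serve to put the arcs in position, to connect the support of $I$, and to rule out a third Jordan--H\"older factor anywhere over $\Mbar_g$.

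\subsection*{Comparison with earlier work}
The three-term axiom is modeled on the stability assignments of \cite{PT24} and the V-stability conditions of \cite{Viv23,FPV24}, which treat rank one. The linear stability conditions that we start from are the higher rank versions of those of Kass and Pagani \cite{KP19}. Our semistable reduction follows the outline of Langton \cite{Lan75}, with torsion classes in the sense of Dickson \cite{Dic66} in place of slopes.

Making independent choices over disjoint loci is a classical source of non-projective spaces, going back to Hironaka. See \cite{BBS83} for quotients by $\mathbb C^*$ and \cite{KS24} for crepant resolutions. The point here is to find a wall whose center is disconnected \emph{within one numerical class}, and stays so under all degenerations of the curve. The use of parabolic weights at nodes goes back to \cite{Bho92}. To prove non-projectivity we pass to the smooth stack of Gieseker bundles \cite{NS99,Sch04}. We use its projectivity over $\TF_g(r,\chi)$ in the form given by Halpern-Leistner and Fernandez Herrero \cite{HLFH25}, and Fringuelli's computation of the Picard group of the universal stack of vector bundles \cite{Fri18}.

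\subsection*{Notation}
We work over $\mathbb C$. Curves are connected, projective and nodal, and sheaves are coherent unless stated otherwise. Torsion-free means pure of dimension $1$. For a sheaf $F$ and a subcurve $Y$, we write $F_Y$ for the quotient of $F|_Y$ by its torsion. For a component $x$ of a curve $C$, we set $\omega_x:=\deg(\omega_C|_x)$.

\section{Stability rules on nodal curves}

In this section we prove Theorem \ref{T:rules}. We fix integers $r\geq1$ and $\chi$, and a family of curves $\mathcal C\to B$ over a Deligne--Mumford stack of finite type.

\subsection{Classes and rules}
Let $C$ be a curve over an algebraically closed field. The class of a sheaf $F$ is $[F]=((r_x(F))_x,\chi(F))$, where $r_x(F)$ is its rank on the component $x$. Let $N_r(C)$ be the set of integer vectors $((r_x)_x,m)$ with $0\leq r_x\leq r$, and put $\bv:=((r,\ldots,r),\chi)$.

In a family over a discrete valuation ring, each component of the geometric special fiber lies in the closure of a unique component of the geometric generic fiber. This defines a specialization map on classes, which is compatible with flat families of sheaves.

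\begin{defn}[Stability rules]\label{D:rule}
A \emph{stability rule} on $C$ is a function $\sigma:N_r(C)\to\{-1,0,1\}$ such that:
\begin{enumerate}
\item[(R1)] $\sigma(0)=0$, and $\sigma((r_x)_x,m)=1$ for $m\gg0$;
\item[(R2)] if $\alpha,\beta,\gamma\in N_r(C)$ have sum $\bv$, then the values of $\sigma$ on them are either all zero, or include both $1$ and $-1$.
\end{enumerate}
A stability rule on $\mathcal C\to B$ is a rule on each geometric fiber, compatible with isomorphisms of geometric points, field extensions and specialization.

We write $\sigma(F)$ for $\sigma([F])$. A sheaf $F$ of class $\bv$ on a geometric fiber is \emph{$\sigma$-semistable} if $\sigma(A)\leq0$ for all $A\subset F$. We let $\cU(\sigma)$ denote the stack of flat families of $\sigma$-semistable sheaves.
\end{defn}

\begin{lemma}\label{L:formal}
Let $\sigma$ be a stability rule on $C$.
\begin{enumerate}
\item We have $\sigma(\bv-\alpha)=-\sigma(\alpha)$.
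\item Let $\alpha,\beta,\alpha+\beta\in N_r(C)$. If $\sigma(\alpha),\sigma(\beta)\geq0$, then $\sigma(\alpha+\beta)=\max(\sigma(\alpha),\sigma(\beta))$. If $\sigma(\alpha),\sigma(\beta)\leq 0$, then $\sigma(\alpha+\beta)=\min(\sigma(\alpha),\sigma(\beta))$.
\item Semistable sheaves are torsion-free.
\item If $F$ is semistable and $0=A_0\subset\cdots\subset A_n=F$ satisfies $\sigma(A_i)=0$ for all $i$, then $\bigoplus_iA_{i+1}/A_i$ is semistable.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2), apply (R2) to $(\alpha,\bv-\alpha,0)$ and to $(\alpha,\beta,\bv-\alpha-\beta)$. By (2), all classes $(0,m)$ with $m>0$ have the same sign, which is $1$ by (R1). This gives (3). For (4), every subsheaf $A/A_i\subset A_{i+1}/A_i$ has $\sigma(A/A_i)\leq0$, since otherwise $\sigma(A)=1$. A subsheaf of the direct sum is an iterated extension of such sheaves, so we conclude by (2).
\end{proof}

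The assertions of Theorem \ref{T:rules} are \'etale local on $B$. Until the end of its proof, we therefore assume that $B$ is an affine scheme and that $\mathcal C\to B$ is projective.

\begin{lemma}\label{L:open}
The stack $\cU(\sigma)$ is open in the stack of sheaves on $\mathcal C/B$, and it is of finite type over $B$.
\end{lemma}
\begin{proof}
The scheme $B$ is a finite union of irreducible locally closed subsets over which the dual graph is constant. Over each of them, every class is a specialization of a class on the geometric generic fiber. By (R1) and Lemma \ref{L:formal}(1), there is thus a constant $m_0$ such that, on all fibers, $\sigma((r_x)_x,m)=\sgn(m)$ when $|m|\geq m_0$.

The subsheaves of a semistable sheaf have Euler characteristic less than $m_0$, so the semistable sheaves form a bounded family \cite[Thm.~3.3.7]{HL10}.

A sheaf of class $\bv$ is unstable if and only if it has a quotient $Q$ with $\sigma(Q)=-1$, and then $\chi(Q)<m_0$. In a family over a scheme of finite type, the quotients with $\chi(Q)<m_0$ have finitely many Hilbert polynomials, so they are parameterized by a proper relative Quot scheme. On it the function $\sigma(Q)$ is invariant under specialization, and hence locally constant. Therefore the unstable locus is closed.
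\end{proof}

\subsection{Semistable reduction}
Let $R$ be a complete discrete valuation ring over $B$, with uniformizer $\varpi$ and algebraically closed residue field. Let $C_0$ be the special fiber of $\mathcal C_R$, and let $F_\eta$ be a sheaf on the generic fiber, viewed as a quasi-coherent sheaf on $\mathcal C_R$. A \emph{lattice} is a coherent subsheaf $\Lambda\subset F_\eta$ with $\Lambda[\varpi^{-1}]=F_\eta$. It is automatically $R$-flat.

\begin{defn}[The torsion class]
Let $\cT$ be the collection of sheaves $M$ on $\mathcal C_R$ that are killed by a power of $\varpi$ and have the following property: every nonzero quotient $Q$ of $M/\varpi M$ with $[Q]\in N_r(C_0)$ satisfies $\sigma(Q)=1$.
\end{defn}

\begin{lemma}\label{L:torsion}
The following hold.
\begin{enumerate}
\item $\cT$ is closed under extensions.
\item An unstable sheaf of class $\bv$ on $C_0$ has a nonzero subsheaf in $\cT$.
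\item Let $\Lambda$ be a lattice in a sheaf $F_\eta$ of class $\bv$, and let $M\subset F_\eta/\Lambda$ belong to $\cT$. For each $j\geq0$, the sheaf $(\varpi^jM)[\varpi]:=\ker(\varpi|_{\varpi^jM})$ is zero or has sign $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
A quotient of an extension of $M''$ by $M'$ is an extension of a quotient of $M''$ by a quotient of $M'$. So (1) follows from Lemma \ref{L:formal}(2).

For (2), note that sheaves of sign $1$ have Euler characteristic bounded below. Among the subsheaves of sign $1$, choose $A$ to minimize first $\sum_xr_x(A)$ and then $\chi(A)$. All proper subsheaves of $A$ have sign at most $0$, so all nonzero quotients of $A$ have sign $1$.

For (3), the sheaf $(\varpi^jM)[\varpi]$ is contained in $\varpi^{-1}\Lambda/\Lambda$, so its class lies in $N_r(C_0)$. The kernel and cokernel of $\varpi$ on $\varpi^jM$ have the same class, because generic lengths and Euler characteristics are additive. The cokernel $\varpi^jM/\varpi^{j+1}M$ is a quotient of $M/\varpi M$, so it is zero or has sign $1$.
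\end{proof}

\begin{prop}\label{P:langton}
If $F_\eta$ is geometrically $\sigma$-semistable, then it has a lattice $\Lambda$ such that $\Lambda/\varpi\Lambda$ is $\sigma$-semistable.
\end{prop}
\begin{proof}
Suppose not. By Lemma \ref{L:torsion}(2), there is an infinite chain of lattices $\Lambda_0\subsetneq\Lambda_1\subsetneq\cdots$ with $\Lambda_{n+1}\subset\varpi^{-1}\Lambda_n$ and $\Lambda_{n+1}/\Lambda_n\in\cT$. Then $M_n:=\Lambda_n/\Lambda_0$ lies in $\cT$. Consider the quasi-coherent sheaf $D:=\bigcup_nM_n\subset F_\eta/\Lambda_0$, and set
\[
A_j:=(\varpi^jD)[\varpi]\subset\varpi^{-1}\Lambda_0/\Lambda_0 .
\]
No $A_j$ vanishes. Otherwise we would have $\varpi^jD=0$, and our chain would lie in the coherent sheaf $\varpi^{-j}\Lambda_0$.

Each $A_j$ equals $(\varpi^jM_n)[\varpi]$ for $n\gg0$, so $\sigma(A_j)=1$ by Lemma \ref{L:torsion}(3). In particular $\chi(A_j)$ is bounded below, and the decreasing sequence $A_0\supset A_1\supset\cdots$ stabilizes. Say $A_j=A$ for $j\geq j_0$, and put $D':=\varpi^{j_0}D$.

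We claim that $\varpi D'=D'$. Let $s$ be a local section of $D'$ killed by $\varpi^{i+1}$. Then $\varpi^is$ is a section of $A\subset\varpi^{i+1}D'$, so locally $\varpi^i(s-\varpi s')=0$ for a section $s'$ of $D'$. The claim follows by induction on $i$.

It follows that $Q:=(F_\eta/\Lambda_0)/D'$ is divisible, and that $Q[\varpi^n]$ is a quotient of $\varpi^{-n}\Lambda_0/\Lambda_0\cong\Lambda_0/\varpi^n\Lambda_0$. By divisibility, $Q[\varpi^n]$ is flat over $R/\varpi^n$, and multiplication by $\varpi$ identifies the reduction of $Q[\varpi^{n+1}]$ modulo $\varpi^n$ with $Q[\varpi^n]$. Since $R$ is complete, these quotients define an $R$-point of the Quot scheme of $\Lambda_0$. Its kernel is an $R$-flat subsheaf of $\Lambda_0$ with special fiber $A$. The generic fiber of this subsheaf has sign $\sigma(A)=1$, which contradicts the semistability of $F_\eta$.
\end{proof}

\subsection{Moduli spaces}

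\begin{thm}\label{T:moduli}
For every stability rule $\sigma$ on $\mathcal C\to B$, the open substack $\cU(\sigma)$ admits a proper good moduli space relative to $B$.
\end{thm}
\begin{proof}
By \cite[Thm.~A]{AHH23}, a stack of finite type with affine diagonal over a Noetherian base of characteristic $0$ has a separated good moduli space if and only if it is $\Theta$-reductive and $S$-complete. This space is proper if and only if the stack satisfies the existence part of the valuative criterion. In view of Lemma \ref{L:open} and Proposition \ref{P:langton}, it remains to check the first two conditions. The stack of all sheaves on $\mathcal C/B$ satisfies both \cite[Sect.~7]{AHH23}, so in each case we must show that the sheaf added at the missing point is semistable.

For $\Theta$-reductivity, we are given a semistable family $\Lambda$ over a discrete valuation ring, and a filtration of its generic fiber with semistable associated graded. The class of each step is the class of a direct summand of the associated graded, so it has sign $0$. The filtration extends to $\Lambda$ by saturation, and the added sheaf is the associated graded of the special fiber. The steps still have sign $0$ there, so Lemma \ref{L:formal}(4) applies.

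For $S$-completeness, we are given two semistable lattices $\Lambda,\Lambda'$ in the same generic fiber. The subsheaves $\Lambda\cap\varpi^j\Lambda'$ induce opposite filtrations on the two special fibers, and the added sheaf is their common associated graded. Thus each step $A\subset\Lambda/\varpi\Lambda$ has the class of a quotient of $\Lambda'/\varpi\Lambda'$. This gives $\sigma(A)\leq0$ and $\sigma(A)\geq0$, and Lemma \ref{L:formal}(4) applies again.
\end{proof}

\begin{remark}\label{R:closed}
In a stack with a good moduli space, the specialization of a point to the closed point in its fiber is induced by a filtration \cite[Sect.~3]{AHH23}. For $\cU(\sigma)$, the proof above shows that these are exactly the filtrations whose steps have sign $0$. So when $\sigma$ is the sign of a linear function, the fibers of the good moduli space morphism are the usual $S$-equivalence classes.

If $\sigma$ vanishes only on $0$ and $\bv$, then every nonzero map between semistable sheaves is an isomorphism, because its image has sign $0$. In particular, all semistable sheaves are simple.
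\end{remark}

\subsection{Schur's lemma and numerical conditions}
The next proposition is not needed for the construction. It explains the meaning of Theorem \ref{T:main}(1).

\begin{prop}\label{P:schur}
Let $\cU\subset\TF_g(r,\chi)$ be a fine modular compactification, and let $\cU_C$ be its fiber over a stable curve $C$. Let $\mathcal S$ (resp.\ $\mathcal Q$) be the set of classes of nonzero proper subsheaves (resp.\ quotients) of members of $\cU_C$. The following are equivalent:
\begin{enumerate}
\item every nonzero map between members of $\cU_C$ is an isomorphism;
\item $\mathcal S\cap\mathcal Q=\emptyset$.
\end{enumerate}
If they hold, then a torsion-free sheaf of class $\bv$ lies in $\cU_C$ if and only if it has no subsheaf with class in $\mathcal Q$.
\end{prop}
\begin{proof}
We first observe that every torsion-free sheaf $F$ of class $\bv$ receives a nonzero map from a member of $\cU_C$. Indeed, $F$ deforms to a vector bundle on a smooth curve \cite{Fal96}, so $\TF_g(r,\chi)$ is irreducible. Hence $F$ is the special fiber of a lattice $\Lambda$ whose generic fiber lies in $\cU$. After extending the valuation ring, properness provides a lattice $\Lambda'$ with special fiber in $\cU_C$. Rescale it so that $\Lambda'\subset\Lambda$ and $\Lambda'\not\subset\varpi\Lambda$. This gives the required map over an extension of $\mathbb C$, and hence over $\mathbb C$, because $\cU_C$ is of finite type.

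The image of a nonzero non-invertible map between members of $\cU_C$ has class in $\mathcal S\cap\mathcal Q$, so (2) implies (1). Conversely, let $A\subset F$ and $A'\subset F'$ be nonzero proper subsheaves of members, with $[A]=[F'/A']$. Then $A\oplus A'$ has class $\bv$, so some member maps nontrivially to $A$ or to $A'$. This violates (1).

Finally, if $F\notin\cU_C$, then the image of a nonzero map from a member to $F$ has class in $\mathcal Q$. Together with (2), this gives the last assertion.
\end{proof}

\section{A wall with disconnected center}

In this section we construct a linear stability rule over $\Mbar_g$ for which every strictly semistable sheaf has exactly two Jordan--H\"older factors. We then find a deformation invariant that distinguishes two factors of the same class.

\begin{context}\label{C:main}
Let $r,g,\chi$ be as in Theorem \ref{T:main}, and set $h:=r(g-1)$ and $\epsilon:=\chi/2h$. Tensoring by $\omega_C$ replaces $\chi$ by $\chi+2h$, and $\mathcal{H}om(-,\omega_C)$ replaces $\chi$ by $-\chi$. Both are isomorphisms of stacks over $\Mbar_g$. They transport stability rules, the second by $\sigma^\vee((r_x)_x,m)=-\sigma((r_x)_x,-m)$, and they preserve the assertions of Theorem \ref{T:main}. We may therefore assume that $0<\epsilon<\frac12$.
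\end{context}

\subsection{Gluing parabolic bundles}
Write a curve $C$ as a union of subcurves $C_x$ without common components. A torsion-free sheaf $F$ fits into an exact sequence
\begin{equation}\label{E:glue}
0\to F\to\bigoplus_xE_x\to\bigoplus_eQ_e\to0,
\end{equation}
where $E_x=F_{C_x}$ and $Q_e$ is a vector space placed at the node $e$. Here $e$ runs over the nodes joining two different subcurves $C_x$ and $C_y$, and both $E_x$ and $E_y$ surject onto $Q_e$. Conversely, any such data define a torsion-free sheaf, and $\dim Q_e$ is the rank of the free part of its stalk at $e$ \cite{Ses82}.

Suppose now that the $C_x$ are smooth. A \emph{system of weights} consists of numbers $t_{e,x}\in[0,1]$ with $t_{e,x}+t_{e,y}=1$ whenever $e$ joins $x$ and $y$. For a subbundle $E'\subset E_x$, set
\[
\chi_t(E'):=\chi(E')-\sum_{e\ni x}t_{e,x}\dim\operatorname{im}(E'\to Q_e).
\]
We call $E_x$ \emph{$t$-semistable of slope $\phi_x$} if $\chi_t(E')\leq\phi_x\rk E'$ for all $E'$, with equality for $E'=E_x$.

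\begin{lemma}\label{L:glue}
If each $E_x$ is $t$-semistable of slope $\phi_x$, then $\chi(A)\leq\sum_x\phi_xr_x(A)$ for all $A\subset F$, with equality for $A=F$.
\end{lemma}
\begin{proof}
Let $A_x\subset E_x$ be the saturation of the image of $A$, and let $Q_{e,x}$ be the image of $A_x$ in $Q_e$. Then $A$ has finite colength in the kernel of $\bigoplus A_x\to\bigoplus Q_e$. Hence
\[
\chi(A)\leq\sum_x\chi(A_x)-\sum_e\dim(Q_{e,x}+Q_{e,y})\leq\sum_x\chi_t(A_x).
\]
Both inequalities are equalities for $A=F$.
\end{proof}

\begin{remark}\label{R:exist}
Up to a shift of the slope, $t$-semistability is parabolic semistability with weight $t_{e,x}$ on the kernel of $E_x|_e\to Q_e$. A weight equal to $1$ is removed by an elementary modification. On a smooth curve of genus at least $2$, there are semistable parabolic bundles of every rank, degree and parabolic type \cite{MS80}. So if $C_x$ has genus at least $2$, then a $t$-semistable $E_x$ of rank $r_x$ and slope $\phi_x$, with prescribed $\dim Q_e\leq r_x$, exists whenever
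\begin{equation}\label{E:integral}
r_x\phi_x+\sum_{e\ni x}t_{e,x}\dim Q_e\in\bZ .
\end{equation}
This integer is then $\chi(E_x)$. If $\sum_xr_x\phi_x\in\bZ$, then \eqref{E:integral} for all but one $x$ implies \eqref{E:integral} for the remaining one.
\end{remark}

\subsection{Two weighted graphs}

\begin{defn}[Type of a class]
Let $\alpha\in N_r(C)$. The \emph{type} of $\alpha$ is obtained from the dual graph of $C$ by contracting every edge whose endpoints have the same rank in $\alpha$. Each vertex $x$ of the type corresponds to a connected subcurve $C_x$, and is labeled by its arithmetic genus and its rank.
\end{defn}

The type is invariant under specialization, because a node that appears only on the special fiber has the same rank on both branches.

\begin{defn}[The graphs $\Gamma_k$]
Put $k_0:=\lceil30/r\rceil$. For $k\in\{k_0,k_0+1\}$, let $\Gamma_k$ be the graph of Figure \ref{F:graph}, with the following ranks and canonical degrees:
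\[
\begin{array}{c|ccccccc}
x&v_1,v_2&y_1,y_2&y_3&y_4&c_i&a&w\\ \hline
\text{rank}&2&1&1&1&0&r&0\\
\omega_x&1&5&6&rk-20&2i+1&g-1-k&g-23-(r-1)k
\end{array}
\]
For $i=1,2$, the vertex $v_i$ is joined once to each of $y_i$, $y_3$ and $y_4$. Each $y_i$ is joined once to $c_i$, and each of $y_1,y_2,y_3$ is joined once to $w$. There are two or three edges between $y_4$ and $a$, and one or two between $y_4$ and $w$. These numbers are chosen so that $\omega_x$ has the parity of the valence of $x$ for $x=a$ and $x=y_4$.
\end{defn}

The table gives $\sum_x\omega_x=2g-2$, so the parity condition also holds at $w$. The genus of each vertex is determined by $\omega_x=2g_x-2+\operatorname{val}(x)$. The $v_i$ have genus $0$, the vertices $y_1,y_2,y_3$ have genus $2$, and $c_i$ has genus $i+1$. Since $g\geq2r+60$, each of $y_4,a,w$ has $\omega_x\geq10$. Their valences are at most $8$, so they have genus at least $2$.

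Thus $\Gamma_k$ is a stable graph of genus $g$, and its only separating edges are the four edges $y_ic_i$. Its ranks satisfy $\sum_xr_x\omega_x=h$. The two labeled graphs are not isomorphic, because the vertex $y_4$ is the neighbor of the tail of genus $5$, and $\omega_{y_4}$ depends on $k$.

\subsection{The wall}
Let $C$ be a stable curve of genus $g$, and let $\alpha=((r_x)_x,m)$ be a class. Put $\rk_\omega(\alpha):=\sum_xr_x\omega_x$. For $1\leq i\leq4$, consider the separating nodes that cut off a tail of genus $i+1$. Let $J_i(\alpha)$ be the sum, over these nodes, of the rank on the outer branch minus the rank on the branch in the tail. The functions $\rk_\omega$ and $J_i$ are linear and invariant under specialization.

For real numbers $\theta_1,\ldots,\theta_4$, define
\[
\delta(\alpha):=m-\epsilon\rk_\omega(\alpha)-\sum_i\theta_iJ_i(\alpha)=m-\sum_x\phi_xr_x,
\]
where the second equality defines the numbers $\phi_x$. We have $\delta(\bv)=0$, so $\sigma_0:=\sgn\delta$ is a stability rule on the universal curve. On a curve with dual graph $\Gamma_k$, we have $\phi_{v_i}=\epsilon$ and $\phi_{y_i}=\epsilon\omega_{y_i}+\theta_i$.

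\begin{lemma}\label{L:theta}
The numbers $\theta_i$ can be chosen so that:
\begin{enumerate}
\item $\theta_1+\theta_2+\theta_3+\theta_4=\frac12$, and $1,\theta_1,\theta_2,\theta_3$ are linearly independent over $\bQ$;
\item for both graphs $\Gamma_k$ and all $i,n\in\{1,2\}$, the three numbers
\[
s_i:=1-\phi_{y_i},\qquad s'_n:=\tfrac12(n-\phi_{y_3}),\qquad s''_{i,n}:=1+2\epsilon-s_i-s'_n
\]
lie in the interval $(\epsilon,1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition (2) is open, involves only $\theta_1,\theta_2,\theta_3$, and does not depend on $k$. So it suffices to find one solution of (2) and perturb it. Put $b:=(1+4\epsilon)/6$, so that $\epsilon<b<\frac12$. Arrange that $\phi_{y_1}=\phi_{y_2}=1-b$ and $\phi_{y_3}=1-2b$. The three numbers are then $(b,b,b+\frac12)$ for $n=1$, and $(b,b+\frac12,b)$ for $n=2$.
\end{proof}

We fix such a choice from now on.

\begin{defn}[Half classes]
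A \emph{half class} is a class $\alpha\in N_r(C)$ other than $0$ and $\bv$ with $\delta(\alpha)=0$. A \emph{half sheaf} is a sheaf $K$ whose class is a half class, and whose subsheaves $A$ all satisfy $\delta(A)\leq0$.
\end{defn}

\begin{lemma}\label{L:half}
Let $C$ be any stable curve of genus $g$.
\begin{enumerate}
\item A half class $\alpha$ has $\rk_\omega(\alpha)=h$, and all $J_i(\alpha)$ are equal to one odd integer $J(\alpha)$.
\item Every nonzero proper subsheaf $A$ of a half sheaf has $\delta(A)<0$. Hence every nonzero map between half sheaves is an isomorphism.
\item Let $F$ be $\sigma_0$-semistable, and let $A\subset F$ have a half class. Then $A$ and $F/A$ are half sheaves, and they are the two Jordan--H\"older factors of $F$.
\item A nonsplit extension $0\to A\to F\to A'\to0$ of half sheaves with $[F]=\bv$ is $\sigma_0$-semistable, and $A$ is its only subsheaf with a half class.
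\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $\delta(\alpha)=0$. By Lemma \ref{L:theta}(1), all $J_i(\alpha)$ equal one integer $J$, and
\[
2m=\frac{\chi}{h}\rk_\omega(\alpha)+J .
\]
Since $\chi$ is coprime to $h$, we get $\rk_\omega(\alpha)\in\{0,h,2h\}$. All $\omega_x$ are positive, so the two extreme values force $\alpha=0$ or $\alpha=\bv$. In the remaining case $J$ is odd, because $\chi$ is odd. This proves (1).

For (2), a nonzero subsheaf with $\delta=0$ has $\rk_\omega=h$. So it has the same ranks and the same Euler characteristic as the half sheaf, and is equal to it. Part (3) follows from (2) and the additivity of $\delta$, as does the semistability in (4). Finally, a subsheaf of $F$ with a half class maps to $A'$ by zero or by an isomorphism. The second case would split the extension, and in the first case the subsheaf is $A$.
\end{proof}

\subsection{A deformation invariant}
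If $K$ is a half sheaf of type $\Gamma_k$ on a stable curve $C$, we set
\[
n(K):=\chi(K_{C_{y_3}}).
\]
This is well defined, because $y_3$ is the neighbor of the tail of genus $4$. Here the subcurves $C_x$ may be singular or reducible. The exceptions are $C_{v_1}$ and $C_{v_2}$, which are stable three-pointed curves of genus $0$, and hence are copies of $\bP^1$.

\begin{prop}\label{P:invariant}
The function $n$ is locally constant in flat families of half sheaves of type $\Gamma_k$ on stable curves, over a Noetherian base.
\end{prop}
\begin{proof}
Present $K$ as in \eqref{E:glue}, using the subcurves $C_x$ for $x\in\Gamma_k$. We claim that $\dim Q_e=1$ for both edges $e=v_iy_3$.

Suppose that $Q_e=0$ for one of them. Then the rank two bundle $E_{v_i}$ on $\bP^1$ has at most two nonzero quotients $Q_{e'}$, each of dimension $1$. There is a splitting $E_{v_i}=L_1\oplus L_2$ such that each of these quotients kills one of the summands. This is clear if $E_{v_i}\cong\cO(p)^{\oplus2}$. If $E_{v_i}\cong\cO(p)\oplus\cO(q)$ with $p>q$, it holds because the complements to $\cO(p)$ form a torsor under $H^0(\cO(p-q))$, which surjects onto the sum of any two fibers.

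One summand, say $L_1$, therefore maps to zero at both $v_iy_3$ and $v_iy_4$. If it also maps to zero at $v_iy_i$, then $L_1$ is a direct summand of $K$. If not, then $L_2$ maps to zero there, and the sheaf glued from $L_1$ and $E_{y_i}$ is a direct summand of $K$, since the other neighbors of $y_i$ have rank $0$. Both cases contradict Lemma \ref{L:half}(2), and the claim follows.

Let $Y=C_{y_3}$, and let $Y'$ be the complementary subcurve. The remaining neighbors of $y_3$ have rank $0$, so the claim gives
\begin{equation}\label{E:sum}
\chi(K_Y)+\chi(K_{Y'})=\chi(K)+2 .
\end{equation}
Now consider a family over a discrete valuation ring. The quotient $K_Y$ of the generic fiber extends to a flat quotient of the family. Its special fiber, modulo torsion, is the quotient $K_Y$ of the special fiber. Hence $\chi(K_Y)$ does not increase under specialization, and the same holds for $\chi(K_{Y'})$. Their sum is constant by \eqref{E:sum}, so each of them is constant.
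\end{proof}

\subsection{Existence of half sheaves}
Let $C$ be a curve with dual graph $\Gamma_k$. Let $\kappa$ be the class with the ranks of $\Gamma_k$ and Euler characteristic $(\chi+1)/2$. It has $\rk_\omega(\kappa)=h$ and $J_i(\kappa)=1$. So $\kappa$ and $\bv-\kappa$ are half classes, with $J=1$ and $J=-1$ respectively.

\begin{prop}\label{P:exist}
There are half sheaves $K_1,K_2$ of class $\kappa$ and $I$ of class $\bv-\kappa$ on $C$ such that:
\begin{enumerate}
\item $n(K_1)=1$ and $n(K_2)=2$;
\item for each of the three sheaves and each node $e$, the dimension of $Q_e$ is the smaller of the two ranks at $e$;
\item the integers $j_i:=\chi(I_{c_i})$ are the same for both values of $k$.
\end{enumerate}
\end{prop}
\begin{proof}
Prescribe the dimensions of the $Q_e$ by (2). By Lemma \ref{L:glue}, it suffices to find weights and $t$-semistable bundles $E_x$ of slope $\phi_x$.

\medskip\noindent\textit{The sheaves $K_n$.}
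On the edges $v_iy_i$, $v_iy_3$ and $v_iy_4$, put the weights $s_i$, $s'_n$ and $s''_{i,n}$ at the end away from $v_i$. By Lemma \ref{L:theta}(2), the three weights at $v_i$ lie in $(0,1-\epsilon)$ and have sum $2-2\epsilon$.

Take $E_{v_i}=\cO^{\oplus2}$, with three quotients whose kernels are distinct lines in $\mathbb C^2$. Then $\chi_t(E_{v_i})=2\epsilon$. A subbundle isomorphic to $\cO$ surjects onto at least two of the quotients, so it has
\[
\chi_t<1-(2-2\epsilon)+(1-\epsilon)=\epsilon .
\]
A line subbundle of negative degree has $\chi_t\leq0$. Hence $E_{v_i}$ is $t$-semistable of slope $\epsilon$.

The number in \eqref{E:integral} equals $1$ at $y_1$ and $y_2$, and it equals $n$ at $y_3$. Choose the weights on the edges $y_4a$ so that it is an integer at $y_4$. It is then an integer at $a$, because $\sum_x r_x\phi_x=(\chi+1)/2$. Remark \ref{R:exist} provides the remaining bundles, and we obtain $K_n$ with $n(K_n)=n$.

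\medskip\noindent\textit{The sheaf $I$.}
Its ranks are $r-2$ on the $v_i$, $r-1$ on the $y_i$, $r$ on the $c_i$ and $w$, and $0$ on $a$. Take $E_{v_i}=\cO^{\oplus(r-2)}$, with weight $(1-\epsilon)/3$ at each node. Each $Q_e$ is the whole fiber of $E_{v_i}$, so this bundle is $t$-semistable of slope $\epsilon$.

On the edges $y_ic_i$ and $y_iw$ we have $\dim Q_e=r-1\geq1$. We may thus choose the weight on $y_ic_i$ so that \eqref{E:integral} holds at $c_i$. Since $\phi_{c_i}$ does not depend on $k$, we make the same choice for both graphs. We then choose the weights on $y_iw$ so that \eqref{E:integral} holds at $y_i$. It holds automatically at $w$, and we conclude by Remark \ref{R:exist}.
\end{proof}

\begin{lemma}\label{L:ext}
Each of $\Ext^1(I,K_n)$ and $\Ext^1(K_n,I)$ has dimension at least $2$, and contains a class whose middle term is a vector bundle.
\end{lemma}
\begin{proof}
At a node $e$, the two ranks of $K_n$ differ by some $d\geq1$. By Proposition \ref{P:exist}(2), the completed stalks of $K_n$ and $I$ are sums of a free module with $\cO_1^{\oplus d}$ and $\cO_2^{\oplus d}$ respectively, where $\cO_1,\cO_2$ are the two branches. The local ring of the node is a nonsplit extension of the two branches, in either order. So at each node there is a nonzero local extension class with free middle term. Since $H^2$ vanishes on a curve, the global $\Ext^1$ surjects onto the sum of the local ones.
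\end{proof}

\section{Exotic compactifications}

In this section we prove Theorem \ref{T:main}. We keep Context \ref{C:main}.

\subsection{The construction}
Call a half class \emph{special} if its type is $\Gamma_{k_0}$. A special class $\alpha$ has $J(\alpha)=1$, so $\bv-\alpha$ is not special.

\begin{defn}[The rules $\sigma_\pm$]
Both $\sigma_+$ and $\sigma_-$ agree with $\sigma_0$ away from the half classes. For a half class $\alpha$, we set $\sigma_+(\alpha):=\sgn J(\alpha)$ and
\[
\sigma_-(\alpha):=\begin{cases}-\sgn J(\alpha)&\text{if $\alpha$ or $\bv-\alpha$ is special,}\\ \phantom{-}\sgn J(\alpha)&\text{otherwise.}\end{cases}
\]
\end{defn}

\begin{lemma}\label{L:pm}
The functions $\sigma_\pm$ are stability rules on the universal curve, and the stacks $\cU(\sigma_\pm)\subset\cU(\sigma_0)$ are fine modular compactifications. Over irreducible curves, both consist of the stable sheaves.
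\end{lemma}
\begin{proof}
Axiom (R1) and compatibility with specialization are clear. Let $\alpha+\beta+\gamma=\bv$. If $\delta$ does not vanish on all three classes, then it takes both signs on them, and so does $\sigma_\pm$. Otherwise, by Lemma \ref{L:half}(1), the classes are $0,0,\bv$, or they are $0$ and two complementary half classes. Complementary half classes have opposite nonzero signs, so (R2) holds.

Since $\sigma_\pm$ vanishes only on $0$ and $\bv$, Theorem \ref{T:moduli} and Remark \ref{R:closed} show that $\cU(\sigma_\pm)$ is a fine modular compactification. On an irreducible curve all $J_i$ vanish. So there are no half classes, and $\delta$ defines ordinary slope stability.
\end{proof}

Let $q:\cU(\sigma_0)\to U_0$ be the good moduli space morphism. For $n\in\bZ$, let $\Sigma_n\subset|U_0|$ be the set of $S$-equivalence classes having a Jordan--H\"older factor $K$ of special class with $n(K)=n$.

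\begin{lemma}\label{L:disjoint}
The sets $\Sigma_n$ are closed and pairwise disjoint, and only finitely many are nonempty.
\end{lemma}
\begin{proof}
They are disjoint because there are only two Jordan--H\"older factors, of which at most one is special. The pairs $K\subset F$ with $F\in\cU(\sigma_0)$ and $[K]$ special form an open and closed substack of a relative Quot stack, which is proper over $\cU(\sigma_0)$. On this substack $K$ is a half sheaf by Lemma \ref{L:half}(3), so $n(K)$ is locally constant by Proposition \ref{P:invariant}. The set $\Sigma_n$ is the image of the locus where $n(K)=n$. We conclude because $\cU(\sigma_0)$ is quasi-compact and $q$ is closed.
\end{proof}

Put $\Sigma':=\bigcup_{n\neq1}\Sigma_n$. The open substacks $W_-:=U_0\setminus\Sigma'$ and $W_+:=U_0\setminus\Sigma_1$ cover $U_0$.

\begin{defn}[The exotic compactification]
We set
\[
\cU^{\mathrm{ex}}:=\big(\cU(\sigma_-)\cap q^{-1}(W_-)\big)\cup\big(\cU(\sigma_+)\cap q^{-1}(W_+)\big).
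\]
\end{defn}

\begin{prop}\label{P:exotic}
The stack $\cU^{\mathrm{ex}}$ is a fine modular compactification. For the sheaves of Proposition \ref{P:exist} with $k=k_0$, it contains all nonsplit extensions
\[
0\to K_1\to F_1\to I\to0\qquad\text{and}\qquad0\to I\to F_2\to K_2\to0 .
\]
\end{prop}
\begin{proof}
A sheaf over $W_+\cap W_-$ has no subsheaf whose class is special or complementary to a special class. So $\cU(\sigma_+)$ and $\cU(\sigma_-)$ coincide over $W_+\cap W_-$, and $\cU^{\mathrm{ex}}$ equals $\cU(\sigma_\pm)$ over $W_\pm$. The good moduli spaces of $\cU(\sigma_\pm)$ are proper over $U_0$. Their restrictions to $W_\pm$ glue to a good moduli space of $\cU^{\mathrm{ex}}$ that is proper over $U_0$, and hence over $\Mbar_g$. All sheaves in $\cU^{\mathrm{ex}}$ are simple by Lemma \ref{L:pm}.

By Lemma \ref{L:half}(4), the only subsheaf of $F_1$ with a half class is $K_1$, and $\sigma_-(K_1)=-1$. Thus $F_1\in\cU(\sigma_-)$, and it lies over $\Sigma_1\subset W_-$. Likewise $\sigma_+(I)=-1$, so $F_2\in\cU(\sigma_+)$, and it lies over $\Sigma_2\subset W_+$.
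\end{proof}

\subsection{Line bundles on the stack of Gieseker bundles}
Let $\cG$ be the stack of Gieseker bundles of rank $r$ and Euler characteristic $\chi$. Its points are semistable curves $\widetilde C$, with stabilization $\varphi:\widetilde C\to C$, together with a vector bundle $E$ such that $\det E$ is $\varphi$-ample, $\varphi^*\varphi_*E\to E$ is surjective, and $\varphi_*E$ is torsion-free. Let $\cG^\circ\subset\cG$ be the locus where $\widetilde C$ is smooth. We write $\pi$ for the projection from a universal curve. We use the following two results.

\begin{thm}[{\cite[Sect.~3.2 and 3.4]{HLFH25}}]\label{T:gieseker}
The stack $\cG$ is smooth over the stack of prestable curves via $\widetilde C$. Pushforward along $\varphi$ defines a proper Deligne--Mumford morphism $\Phi:\cG\to\TF_g(r,\chi)$. Over any quasi-compact open substack of the target, there is a line bundle on $\cG$ that is ample on the fibers of $\Phi$.
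\end{thm}

\begin{thm}[{\cite[Thm.~A]{Fri18}}]\label{T:picard}
For $g\geq3$ and $r\geq2$, the group $\Pic(\cG^\circ)$ is generated by $\det R\pi_*$ of the four sheaves $\omega$, $E$, $\det E$ and $\omega\otimes\det E$.
\end{thm}

For a line bundle $N$ on the universal stable curve, let $\lambda_N:=\det R\pi_*(F\otimes N)$, a line bundle on $\TF_g(r,\chi)$. Scalar automorphisms of $F$ act on it with weight $\chi(F\otimes N)$. The universal stable curve is smooth as a stack, so its divisor $T_i$ swept out by the tails of genus $i+1$ is Cartier. We call a rational divisor class \emph{linear} if it is a combination of classes from $\Mbar_g$ and of the $\lambda_N$ with $N\in\{\cO,\omega,\cO(T_1),\ldots,\cO(T_4)\}$.

For the next statement, let $(C,K,I)$ and $(C',K',I')$ be two triples as in Proposition \ref{P:exist}, with any values of $k$ and $n$.

\begin{prop}\label{P:nonproj}
Let $\cU$ be a fine modular compactification that contains all stable sheaves on irreducible curves, and all nonsplit extensions
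\[
0\to K\to F\to I\to0\ \text{ on }C,\qquad0\to I'\to F'\to K'\to0\ \text{ on }C'.
\]
Then $\cU$ is not projective.
\end{prop}
\begin{proof}
By Lemma \ref{L:ext}, we can choose lines $P\subset\bP\Ext^1(I,K)$ and $P'\subset\bP\Ext^1(K',I')$ whose general points are vector bundles. The universal extensions, with subsheaves $K\boxtimes\cO(1)$ and $I'\boxtimes\cO(1)$, define maps from $P$ and $P'$ to $\cU$. By Lemma \ref{L:half}, distinct points of either line give non-isomorphic sheaves. So each line maps to a curve in a fiber of $U\to\Mbar_g$. We will show that every line bundle $L$ on $U$ satisfies
\begin{equation}\label{E:opposite}
\deg L|_P+\deg L|_{P'}=0 .
\end{equation}
This rules out relative ampleness. Since $\Phi$ is proper, finite covers of $P$ and $P'$ lift to $\cG$.

\medskip\noindent\textbf{Step 1: the boundary divisors that meet the lifts.}
By Theorem \ref{T:gieseker}, the complement of $\cG^\circ$ is a divisor, and its generic points are vector bundles on curves with one node. The vector bundles of given multidegree on the one-nodal curves of a given topological type form an irreducible stack. So there is one component $D_0$ over the irreducible curves. Over the curves with a tail of genus $i+1$ there are components $D_{i,j}$, indexed by the Euler characteristic $j$ of $E$ on the tail. The remaining components lie over curves with other kinds of separating nodes, so they miss the lifts.

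Suppose that a sheaf $F$ in $P$ or $P'$ lies in $\Phi(D_{i,j})$. By properness of Quot schemes, $F$ has a quotient of Euler characteristic $j$ and a subsheaf of Euler characteristic $j-r$, both of rank $r$ on $c_i$ and rank $0$ elsewhere. The sheaves $K$ and $K'$ have rank $0$ on $c_i$. So, writing $I$ also for $I'$, the sheaf $I_{c_i}$ injects into $F_{c_i}$. This gives $j\geq\chi(F_{c_i})\geq j_i$.

Similarly, the largest subsheaf of $F$ supported on $c_i$ injects into that of $I$. The latter has Euler characteristic $j_i-(r-1)$, so $j\leq j_i+1$.

Let $\cG'\subset\Phi^{-1}(\cU)$ be the complement of all boundary divisors other than $D_0$, $D_{i,j_i}$ and $D_{i,j_i+1}$ for $1\leq i\leq4$. It contains both lifts, and it contains the part of $\Phi^{-1}(\cU)$ lying over irreducible curves.

\medskip\noindent\textbf{Step 2: $\Pic(\cG')_\bQ$ is spanned by linear classes and $\xi:=\det R\pi_*(\det E)$.}
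Since $\cG$ is smooth, $\Pic(\cG')$ is generated by the boundary divisors and by extensions of the generators in Theorem \ref{T:picard}. On $\cG^\circ$, the classes $\det R\pi_*(\omega\otimes\det E)-\xi$ and $\lambda_\omega-\lambda_\cO$ both equal the Deligne pairing $\langle\omega,\det E\rangle$. So the four generators extend to classes in the asserted span.

On $\cG'$, the divisors $D_0$ and $D_{i,j_i}+D_{i,j_i+1}$ are pulled back from $\Mbar_g$. The inclusion $F\subset F(T_i)$ trivializes $\lambda_{\cO(T_i)}-\lambda_\cO$ away from the $D_{i,j}$. The order of this trivialization along $D_{i,j}$ is the Euler characteristic of $F(T_i)$ on the tail, namely $j-r$. Hence
\[
\lambda_{\cO(T_i)}-\lambda_\cO=(j_i-r)\big(D_{i,j_i}+D_{i,j_i+1}\big)+D_{i,j_i+1},
\]
and all boundary divisors of $\cG'$ are linear.

\medskip\noindent\textbf{Step 3: the pullback of $L$ to $\cG'$ is linear.}
Let $C_0$ be an irreducible curve with one node, let $\nu$ be its normalization, and let $E_0$ be a stable bundle on the normalization of rank $r$ and Euler characteristic $\chi$. The saturated subsheaves of $\nu_*E_0$ are the pushforwards of subbundles of $E_0$. So $\nu_*E_0$ is stable, and it lies in $\cU$.

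Join the two preimages of the node by a copy of $\bP^1$, and glue $\cO(1)^{\oplus r}$ to $E_0$. Every gluing gives a Gieseker bundle with pushforward $\nu_*E_0$. Since $E_0$ is simple, the isomorphism classes of these bundles form a torsor under $\mathrm{PGL}_r$. As $r\geq2$, this fiber of $\Phi$ has positive dimension, so there is a complete curve $Z$ with a nonconstant map to it.

Linear classes have degree $0$ on $Z$, whereas the line bundle of Theorem \ref{T:gieseker} has positive degree. By Step 2, it follows that $\deg\xi|_Z\neq0$. The pullback of $L$ has degree $0$ on $Z$, so $\xi$ does not occur in its expression.

\medskip\noindent\textbf{Step 4: the degrees of linear classes.}
We have $\deg\lambda_N|_P=\chi(K\otimes N)$ and $\deg\lambda_N|_{P'}=\chi(I'\otimes N)$. Recall that $\chi(K)+\chi(I')=\chi$, that both sheaves have $\rk_\omega=h$, and that $J_i(K)=1=-J_i(I')$. So the sum of the two degrees is $\chi$ for $N=\cO$ and $N=\cO(T_i)$, and it is $\chi+2h$ for $N=\omega$. In each case this is the weight of the scalars on $\lambda_N$.

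Hence, for every linear class, the sum of its degrees on $P$ and $P'$ equals its weight. The pullback of $L$ has weight $0$, and \eqref{E:opposite} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
For (1), we use Proposition \ref{P:exotic}. The composition $F_1\to I\to F_2$ is nonzero, and $F_1\not\cong F_2$ because they lie over the disjoint sets $\Sigma_1$ and $\Sigma_2$. By Lemma \ref{L:pm}, the stack $\cU^{\mathrm{ex}}$ consists of the stable sheaves over irreducible curves. It is not projective by Proposition \ref{P:nonproj}, applied to $(C,K_1,I)$ and $(C,K_2,I)$.

For (2), we take $\cU(\sigma_-)$. Choose $(C,K,I)$ with $k=k_0$ and $(C',K',I')$ with $k=k_0+1$. Then $[K]$ is special, so $\sigma_-(K)=-1$. Neither $[I']$ nor $[K']$ is special, so $\sigma_-(I')=-1$. By Lemma \ref{L:half}(4), the stack $\cU(\sigma_-)$ contains both families of extensions in Proposition \ref{P:nonproj}, and hence it is not projective.
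\end{proof}

\end{document}
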